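\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\Bif}{\operatorname{Bif}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Robust Bifurcations near Latt\`es Maps}
\author{Claude}
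\date{Autonomous unpublished manuscript}

\begin{abstract}
We study where robust bifurcations occur in the space of holomorphic endomorphisms of $\PP^k$ of degree $d$, for all $k,d\ge2$. We prove that every Latt\`es map lies in the closure of the interior of the bifurcation locus, and is even a Lebesgue density point of this interior. This answers a question of Dujardin, previously settled for $k=2$ and large degree. In a generic one-parameter family through a Latt\`es map, all nearby parameters bifurcate. In the opposite direction, we show that the bifurcation locus is not the closure of its interior. The main tool is a blender, obtained from a covering property for paths drawn on hypersurfaces, which needs no dominated splitting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The theory of Ma\~n\'e, Sad and Sullivan \cite{MSS} and of Lyubich \cite{Ly} divides every holomorphic family of rational maps into a stable set and a bifurcation locus, and shows that the latter is nowhere dense. Berteloot, Bianchi and Dupont \cite{BBD} extended this division to endomorphisms of $\PP^k$. For $k\ge2$, however, stability is no longer dense. Bianchi and Taflin \cite{BT} found a family in which every parameter bifurcates, and Dujardin \cite{D1} found open sets of bifurcations in the space of all endomorphisms of any given degree. Taflin \cite{Ta} produced such sets near polynomial products with a bifurcating factor. Stronger forms of this phenomenon now have arithmetic applications \cite{GTV,GT}. These constructions start from maps of a specially chosen form, which leaves a basic question: \emph{Which bifurcations are limits of robust ones?}

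Latt\`es maps are the natural test case. They minimize the Lyapunov exponents and belong to the bifurcation locus \cite{BBD}. Berteloot and Bianchi \cite{BB} showed that this locus has full Hausdorff dimension near isolated Latt\`es parameters. Dujardin \cite{D1} asked whether there are open sets of bifurcations near every Latt\`es map. To our knowledge, the best result so far is Biebler's \cite{Bi}. It gives a positive answer on $\PP^2$ when the degree exceeds a bound depending on the underlying torus.

Here we answer the question for all Latt\`es maps, in every dimension and degree. We also settle, in the negative, the broader question of whether every bifurcation is a limit of robust ones (see \cite{D1} and the survey \cite{D2}).

Our starting point is the mechanism that Nassiri and Pujals \cite{NP} used for robust transitivity of symplectic maps. They obtain blenders, in the sense of Bonatti and D\'iaz \cite{BD}, from a covering property of an iterated function system. In a separate step they connect the relevant invariant manifolds to the blender. We follow the same two steps, with the postcritical set in the role of the invariant manifolds.

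Section \ref{s:prelim} fixes the definitions. The results are stated in Sections \ref{s:AB} and \ref{s:C}, and the method is described in Sections \ref{s:tool} and \ref{s:model}.

\subsection{Preliminaries and definitions}\label{s:prelim}

Throughout, $k\ge2$ and $d\ge2$, and $\cH_d$ is the complex manifold of holomorphic endomorphisms of $\PP^k$ of algebraic degree $d$. The \emph{Julia set} $J_g$ of $g\in\cH_d$ is the support of its equilibrium measure $\mu_g$. We use three standard facts \cite{DS}: the set $J_g$ is totally invariant, the preimages of a generic point equidistribute to $\mu_g$, and $\mu_g$ depends continuously on $g$.

Let $(f_\tau)_{\tau\in\cU}$ be a holomorphic family in $\cH_d$. Its \emph{bifurcation locus} is the support of $dd^c\mathcal L$, where $\mathcal L(\tau)$ is the sum of the Lyapunov exponents of $\mu_{f_\tau}$. The bifurcation locus of the whole family $\cH_d$ is denoted by $\Bif$. For $N\ge1$, the set
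$$\mathcal P_N=\{(\tau,f_\tau^N(c)):\ c\in\Crit(f_\tau)\}$$
is an analytic hypersurface of $\cU\times\PP^k$.

\begin{definition}[Misiurewicz parameter]
A parameter $\tau_0$ is \emph{Misiurewicz} if there are $N\ge1$ and a repelling periodic point $p(\tau)\in J_{f_\tau}$, holomorphic near $\tau_0$, such that $(\tau_0,p(\tau_0))\in\mathcal P_N$ and the graph of $p$ is not contained in $\mathcal P_N$.
\end{definition}

\begin{theorem}[\cite{BBD}]\label{t:BBD}
In any holomorphic family, the bifurcation locus is the closure of the set of Misiurewicz parameters.
\end{theorem}

\begin{definition}[Latt\`es map, see \cite{BL,Dp}]
A map $f\in\cH_d$ is \emph{Latt\`es} if $f\circ\pi=\pi\circ L$, where
\begin{itemize}
\item[-] $\pi:\CC^k\to\PP^k$ is the quotient map of a discrete cocompact group $\Gamma$ of holomorphic affine isometries;
\item[-] $L$ is affine, and its linear part is $\lambda:=\sqrt d$ times a unitary map.
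\end{itemize}
\end{definition}

For such a map $\mu_f$ comes from Lebesgue measure, so $J_f=\PP^k$.

\subsection{Robust bifurcations near Latt\`es maps}\label{s:AB}

Our main result says that most small perturbations of a Latt\`es map bifurcate robustly.

\begin{maintheorem}\label{t:A}
Every Latt\`es map $f\in\cH_d$ belongs to the closure of the interior of $\Bif$. Moreover, $f$ is a Lebesgue density point of this interior.
\end{maintheorem}

No choice of iterate or of a special perturbation is involved. In fact, one generic parameter is enough.

\begin{maintheorem}\label{t:B}
For every Latt\`es map $f\in\cH_d$ there is a proper linear subspace $W\subset T_f\cH_d$ with the following property. If $(f_\tau)_{|\tau|<1}$ is a holomorphic one-parameter family with $f_0=f$ and $\partial_\tau f_\tau|_{\tau=0}\notin W$, then the bifurcation locus of this family contains a neighborhood of $0$.
\end{maintheorem}

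Both theorems follow from a parametric statement, Theorem \ref{t:param}.

\begin{remark}\label{r:sym}
Some condition on the tangent vector is necessary. Let $(R_\tau)$ be a family of rational maps with $R_0$ Latt\`es. Their symmetric squares form a family on $\PP^2$ through a Latt\`es map, whose function $\mathcal L$ is twice the Lyapunov exponent of $R_\tau$. Its bifurcation locus is therefore nowhere dense. We do not decide whether a Latt\`es map itself lies in the interior of $\Bif$ (Problem \ref{q:interior}).
\end{remark}

\subsection{Bifurcations far from robust ones}\label{s:C}

The first assertion of Theorem \ref{t:A} does not extend to all bifurcation parameters.

\begin{maintheorem}\label{t:C}
For all $k,d\ge2$ there is an open set $\cV\subset\cH_d$ such that $\Bif\cap\cV$ is nonempty and nowhere dense. In particular, $\Bif$ is not the closure of its interior.
\end{maintheorem}

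The examples are close to skew products over a Cantor set. For skew products, Astorg and Bianchi \cite{AB} obtained rich bifurcations under hypotheses that exclude precisely such a base.

\subsection{Blenders and iterated function systems}\label{s:tool}

A system of contractions $\phi_i$ has the covering property of \cite{NP} if $D\subset\bigcup_i\phi_i(D)$ for some open set $D$. Every point of $D$ can then be kept in $D$ forever by choosing one inverse map after another. Geometrically, there is a class of disks, each of which contains a piece that is mapped to a disk of the same class. In \cite{D1,Ta} this class is preserved thanks to an invariant cone field.

A Latt\`es map is conformal for a flat metric, so after perturbation the direction of a hypersurface may drift freely. The hypersurface may become parallel to the critical set and then fall into it entirely. We therefore replace disks by \emph{routes}, which are paths of unbounded length together with a strip of hypersurface around them. The use of arcs that avoid a bad region recalls \cite{LP}. The additional resource here is that complex hypersurfaces do not disconnect, so a route can make detours.

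\subsection{Heuristic model}\label{s:model}

In flat coordinates, the postcritical set of $f$ is a union of hyperplanes. A perturbation $f+t\dot f$ moves one of them by $t\varphi(y)$, where $\varphi$ is an explicit series and $y$ ranges over the hyperplane. After about $\log(1/|t|)$ iterates this displacement has definite size. Each small piece is still almost parallel to the original hyperplane. But if $\varphi$ is not constant, distant pieces lie at different heights, and a path joining them is a route to which the blender applies. So the postcritical set meets a repeller. It does not do so for $f$ itself, and hence this intersection is a bifurcation.

\medskip
Section \ref{s:ifs} treats inverse branches near a Latt\`es map, and Section \ref{s:blender} constructs the blender. Section \ref{s:disp} shows that $\varphi$ is generically nonconstant. Section \ref{s:param} combines these results. The main theorems are proved in Section \ref{s:proofs}, and Section \ref{s:problems} lists some problems.

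\section{Iterated function systems near a Latt\`es map}\label{s:ifs}

From now until the proof of Theorem \ref{t:C}, we fix a Latt\`es map $f$ and its data $\Gamma,\pi,L$. We recall the geometry of $\pi$ and then give a criterion for bifurcation.

\subsection{Mirrors}\label{s:mirrors}

For a complex affine hyperplane $H\subset\CC^k$, let $m(H)$ be the order of the cyclic subgroup of $\Gamma$ that fixes $H$ pointwise. We call $H$ a \emph{mirror} if $m(H)\ge2$, and we write $\cM$ for the union of the mirrors. A point lying on exactly one mirror is \emph{regular}.

The translations in $\Gamma$ form a lattice of finite index. Hence the mirrors are locally finite and form finitely many $\Gamma$-orbits. They have finitely many directions $\ker\ell_1,\dots,\ker\ell_q$, where the $\ell_i$ are linear forms of norm one. Summing lattice vectors over the reflections in a mirror shows that the translations preserving this mirror act cocompactly on it. We fix $s_0,\theta>0$ and $Q$ such that
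\begin{itemize}
\item[-] distinct parallel mirrors are at distance at least $s_0$;
\item[-] distinct mirror directions make an angle at least $3\theta$;
\item[-] each unit ball meets at most $Q$ mirrors.
\end{itemize}
The angle between two hyperplanes means the Hermitian angle between their normal lines.

Since $\CC^k/\Gamma$ is smooth, every point stabilizer is generated by reflections, by the Chevalley--Shephard--Todd theorem. Thus $\cM$ is the critical set of $\pi$. Let $B=\pi(\cM)$, an algebraic hypersurface, and let $B^\circ\subset B$ be the image of the regular points. The canonical bundle of a torus is trivial, so the ramification formula gives $\sum_Z(1-1/m(Z))\deg Z=k+1$, summed over the components $Z$ of $B$. Therefore
\begin{equation}\label{e:deg}
\deg B\le 2(k+1).
\end{equation}

Differentiating $f\circ\pi=\pi\circ L$ shows that $L$ sends mirrors to mirrors, and that
\begin{equation}\label{e:pc}
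f^N(\Crit f)\subset B\quad\text{for all }N\ge1.
\end{equation}
The Euclidean metric descends to $\PP^k\setminus B$, and $f$ multiplies it by $\lambda$.

Let $H_0$ be a hyperplane and put $H_j=L^jH_0$ and $m_j=m(H_j)$. For each $j\ge0$ choose orthonormal affine coordinates $(y,u)\in\CC^{k-1}\times\CC$ such that $H_j=\{u=0\}$ and $L$ reads $(y,u)\mapsto(\lambda y,\lambda u)$ from each system to the next. The formula
$$\Xi_j(y,u^{m_j})=\pi(y,u)$$
defines a holomorphic map $\Xi_j(y,v)$. It is a local biholomorphism wherever $(y,u)$ lies on no mirror other than $H_j$. In these charts $f$ reads
\begin{equation}\label{e:model}
F_j(y,v)=(\lambda y,\ \lambda^{m_{j+1}}v^{m_{j+1}/m_j}).
\end{equation}
In particular $m_j$ divides $m_{j+1}$, and $\pi(H_j)$ is critical exactly when $m_j<m_{j+1}$.

\subsection{Inverse branches and bifurcations}

A non-persistent intersection of the postcritical set with a repeller in the Julia set forces bifurcation \cite{D1}. Near $f$, non-persistence comes for free from \eqref{e:pc}.

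\begin{proposition}\label{p:criterion}
Let $(f_\tau)$ be a holomorphic family with $f_0=f$, let $Y\subset\PP^k\setminus B$ be compact, and let $\lambda^n\ge10$. There is a ball $\cU_0$ around $0$ with the following property. If $\tau_1\in\cU_0$, $N\ge1$, and some point of $f_{\tau_1}^N(\Crit f_{\tau_1})$ has its whole forward $f_{\tau_1}^n$-orbit in $Y$, then $\tau_1$ is in the bifurcation locus of the family.
\end{proposition}

\begin{proof}
Choose $\varrho>0$ so that the balls $D(y,3\varrho)$, $y\in Y$, of the flat metric are embedded Euclidean balls in $\PP^k\setminus B$. Call $(y,y')\in Y^2$ a \emph{step} if $f^n(y)\in D(y',\varrho)$. By \eqref{e:pc}, a step determines an inverse branch of $f^n$ on $D(y',3\varrho)$ that sends $f^n(y)$ to $y$. It is a similarity of ratio $\lambda^{-n}$.

By compactness, if $\cU_0$ is small, all these branches continue to inverse branches
$$h_{y,y',\tau}:D(y',\varrho)\to D(y,\varrho/2)$$
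of $f_\tau^n$ that are $\frac12$-Lipschitz and holomorphic in $\tau\in\cU_0$. We may assume that whenever $y$ and $y'=f_\tau^n(y)$ lie in $Y$, the pair $(y,y')$ is a step, $f^n(y)\in D(y',\varrho/2)$, and $h_{y,y',\tau}(y')=y$. Since $\mu_{f_\tau}\to\mu_f$, we may also assume that every ball $D(y,\varrho)$, $y\in Y$, meets $J_{f_\tau}$.

For a sequence $(y_j)_{j\ge0}$ of consecutive steps, the maps
$$h_{y_0,y_1,\tau}\circ\dots\circ h_{y_{j-1},y_j,\tau}$$
converge to a point $x(\tau)\in D(y_0,\varrho)$ that is holomorphic in $\tau\in\cU_0$. This point lies in $J_{f_\tau}$, because that set is closed and backward invariant. Since $x(0)\notin B$, the analytic set
$$\{\tau\in\cU_0:(\tau,x(\tau))\in\mathcal P_{N'}\}$$
does not contain $0$. So it has empty interior, for every $N'\ge1$ and every such sequence.

Now let $(y_j)$ be the orbit in the statement, so that $x(\tau_1)=y_0$. By compactness of $Y$ there are $j<j'$, with $j$ arbitrarily large, such that $(y_{j'-1},y_j)$ is a step. Repeating the block $y_j,\dots,y_{j'-1}$ gives an eventually periodic sequence. Its point $x_j(\tau)$ is mapped by $f_\tau^{nj}$ to a repelling periodic point $p_j(\tau)\in J_{f_\tau}$, and $x_j\to x$ uniformly.

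Apply Hurwitz's theorem to a local equation of $\mathcal P_N$. It gives $\tau_j'\to\tau_1$ with $(\tau_j',x_j(\tau_j'))\in\mathcal P_N$. The graph of $p_j$ then meets $\mathcal P_{N+nj}$ over $\tau_j'$, and by the previous paragraphs it is not locally contained in it. So $\tau_j'$ is Misiurewicz, and Theorem \ref{t:BBD} applies.
\end{proof}

\section{Routes and blenders}\label{s:blender}

In this section we define a class of objects with the covering property for all maps near $f$.

\subsection{Detours}

By a \emph{hypersurface} $S$ we now mean a complex manifold of dimension $k-1$ with a holomorphic immersion into $\CC^k$. It carries the induced metric. We say that $S$ is \emph{$(\rho,\kappa)$-flat} at $x$ if a neighborhood of $x$ is a graph, over the ball of radius $\rho$ about $x$ in the affine tangent hyperplane, of a holomorphic function whose second derivative has norm at most $\kappa$.

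\begin{lemma}\label{l:detour}
Given $\theta'>0$ and $0<a\le1/10$, there are $b\in(0,a]$ and $\kappa>0$ with the following property. Let $S$ be $(1,\kappa)$-flat along a path $\gamma:[0,1]\to S$. Let $\cA$ be a set of mirrors, each making an angle at least $\theta'$ with $TS$ along $\gamma$. Then there is a path $\gamma'$ in $S$ with
$$\dist_S(\gamma'(s),\gamma(s))\le a,\qquad \dist(\gamma'(s),\cA)\ge b\qquad\text{for all }s.$$
If the endpoints of $\gamma$ are at distance at least $a$ from $\cA$, they can be kept fixed.
\end{lemma}

\begin{proof}
Consider the collections of at most $Q$ complex affine functions on $\CC^{k-1}$ whose gradients have norm in $[\sin\theta',1]$ and whose values at $0$ have modulus at most $1$. They form a compact set. The complement of finitely many complex hyperplanes in a ball is dense and connected. So there are $0<b<b_1<a$ such that, for every collection,
\begin{enumerate}
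\item some point of norm less than $a/10$ gives all the functions modulus at least $2b_1$;
\item two points of norm at most $a/4$ where all moduli are at least $b_1/2$ can be joined, in the ball of radius $a/2$, by a path on which all moduli are at least $2b$.
\end{enumerate}
Take $\kappa<b$ small. Cut $\gamma$ at points $x_l$ into pieces of diameter at most $a/10$ in $S$. On the tangent hyperplane at $x_l$, the distances to the mirrors of $\cA$ that meet the unit ball about $x_l$ are the moduli of such a collection. Near $x_l$, the hypersurface is $\kappa$-close to this hyperplane.

By (1), we can move $x_l$ by at most $a/9$ in $S$ to a point $x_l'$ at distance at least $b_1$ from $\cA$. An endpoint that is already this far is left in place. By (2), applied in the graph chart at $x_l$, we can join $x_l'$ to $x_{l+1}'$ at distance at least $b$ from $\cA$. These arcs form $\gamma'$.
\end{proof}

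\subsection{The covering property}

\begin{definition}[route]\label{d:route}
An \emph{$(\eta,r,w)$-route} is a hypersurface $S$ with a path $\gamma$ in $S$ such that
\begin{itemize}
\item[\textbf{R}-1] $\gamma$ stays at distance at least $\eta$ from $\cM$;
\item[\textbf{R}-2] $S$ is $(r,1)$-flat along $\gamma$;
\item[\textbf{R}-3] if $TS$ makes an angle less than $\theta$ with $\ker\ell_i$ along all of $\gamma$, then $\diam\ell_i(\gamma)\ge w$.
\end{itemize}
\end{definition}

Thus a route may be parallel to a mirror, provided that its height over the mirror varies. The next proposition is the blender property.

\begin{proposition}\label{p:blender}
Given $\eta,r,w>0$, there are an integer $n$ with $\lambda^n\ge10$, a compact set $Y\subset\PP^k\setminus B$ and a neighborhood $\cV$ of $f$ in $\cH_d$ with the following property. For every $g\in\cV$ and every $(\eta,r,w)$-route $(S,\gamma)$, some point of $\pi(S)$ has its whole forward $g^n$-orbit in $Y$.
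\end{proposition}

\begin{proof}
\emph{Step 1: constants.} By compactness there is $c\in(0,1)$ such that every hyperplane at angle at least $\theta$ from all mirror directions contains a unit vector $\xi$ with $|\ell_i(\xi)|\ge c$ for all $i$.

Decreasing $\eta,r,w$ only enlarges the class of routes. So we first assume $w\le\min(c/6,s_0/100)$. Let $b$ be given by Lemma \ref{l:detour} for $\theta'=\theta/2$ and $a=w/2$, and assume $\eta\le b/2$ and $r\le\eta/4$. Next take $n$ such that $L^n$ preserves each mirror direction and $\Lambda=\lambda^n$ is large compared with all these constants.

On $\Omega=\{x:\dist(x,\cM)>\eta/2\}$, and on a uniform neighborhood of it, $\pi$ is a local biholomorphism with uniform bounds. Also $g^n\circ\pi\circ L^{-n}$ tends uniformly to $\pi$ as $g\to f$. So for $g$ near $f$ there is a holomorphic map $E_g:\Omega\to\CC^k$ with
$$\pi\circ E_g\circ L^n=g^n\circ\pi\quad\text{on }L^{-n}\Omega.$$
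By Cauchy's estimates, $E_g$ tends uniformly to the identity in the $C^2$ sense. We choose $\cV$ last, so that $E_g$ is as close to the identity as needed.

\emph{Step 2: a short path after expansion.} Let $(S,\gamma)$ be a route. The hypersurface $L^nS$ is $(\Lambda r,1/\Lambda)$-flat along $L^n\gamma$. Hence it is $(1,O(1/\Lambda))$-flat at all points within distance $3$ of this path. Since $\gamma$ is connected, one of the following cases occurs.

\emph{Case (a): at some point of $\gamma$, $TS$ has angle at least $\theta$ with every mirror direction.} At the image of this point, lift to $L^nS$ the unit tangent segment in a direction $\xi$ as in Step 1. The resulting path $\gamma_*$ satisfies $\diam\ell_i(\gamma_*)\ge c/2\ge3w$ for every $i$. Let $\cA$ be the set of all mirrors.

\emph{Case (b): $TS$ stays at angle less than $\theta$ from a single $\ker\ell_i$.} By \textbf{R}-3, the plane curve $\ell_i(L^n\gamma)$ has diameter at least $\Lambda w\ge s_0$. The mirrors of direction $\ker\ell_i$ project under $\ell_i$ to an $s_0$-separated set. So some point of this curve is at distance at least $s_0/4$ from that set. Follow $L^n\gamma$ from this point, in a suitable direction, until $\ell_i$ has moved by $3w$. This gives a subpath $\gamma_*$ with $\diam\ell_i(\gamma_*)\ge3w$ that stays at distance at least $2w$ from the mirrors of direction $\ker\ell_i$. Let $\cA$ be the set of all other mirrors.

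\emph{Step 3: the next route.} In both cases Lemma \ref{l:detour} applies to $\gamma_*$ and $\cA$. It gives a path $\gamma'$ in $L^nS$, within distance $3$ of $L^n\gamma$, at distance at least $b\ge2\eta$ from all of $\cM$. We have $\diam\ell_i(\gamma')\ge2w$ for every $i$ in Case (a), and for the distinguished $i$ in Case (b).

We claim that $E_g(L^nS\cap\Omega)$, with the path $E_g\gamma'$, is an $(\eta,r,w)$-route. Conditions \textbf{R}-1 and \textbf{R}-2 hold because $\Lambda$ is large and $E_g$ is $C^2$ close to the identity. For the same reason, the diameters just listed remain at least $w$. This gives \textbf{R}-3 in Case (a). In Case (b) the new tangent planes are within $2\theta$ of $\ker\ell_i$, so \textbf{R}-3 imposes nothing in the other directions. The claim follows.

\emph{Step 4: iteration.} We obtain routes $(S_j,\gamma_j)$. Here $S=S_0\supset S_1\supset\cdots$ are open subsets of $S$, with immersions $\iota_{j+1}=E_g\circ L^n\circ\iota_j$. Let $K_j$ be the closed $r/2$-neighborhood of $\gamma_j$ for the metric induced by $\iota_j$. It is compact by \textbf{R}-2.

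In this metric $\gamma_{j+1}$ lies within $3/\Lambda$ of $\gamma_j$, and lengths are at most $2/\Lambda$ times those induced by $\iota_{j+1}$. Hence $K_{j+1}\subset K_j$. For $x\in\bigcap_jK_j$, every $\iota_j(x)$ is at distance at least $\eta/2$ from $\cM$. Since $\pi\iota_j(x)=g^{nj}(\pi\iota_0(x))$, we can take $Y=\pi(\{x:\dist(x,\cM)\ge\eta/2\})$.
\end{proof}

\section{Displacement of the postcritical set}\label{s:disp}

To use the blender we must find a route in the postcritical set. This section supplies the first-order information needed for that.

\subsection{Good points}

A mirror $H$ is \emph{terminal} if $m(L^jH)=m(H)$ for all $j\ge0$. A hyperplane $H_0$ is an \emph{entry} if $LH_0$ is terminal and $m(H_0)<m(LH_0)$. We use the same words for the images under $\pi$. Entries exist: follow any critical component until the last time that the bounded quantity $m$ increases.

Let $H_0$ be any hyperplane such that $H_1$ is terminal. For $y\in H_0$, let $\delta_j(y)$ be the distance from $L^jy$ to the mirrors other than $H_j$. The point $y$, and also $\pi(y)$, is \emph{good} if $\inf_{j\ge1}\delta_j(y)>0$. A path is \emph{good} if this infimum is bounded below along it. Since $L$ sends mirrors to mirrors,
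\begin{equation}\label{e:delta}
\delta_{j+1}(y)\le\lambda\,\delta_j(y).
\end{equation}
In particular, $y$ is good if and only if $Ly$ is good.

\begin{lemma}\label{l:good}
Good points are dense in $H_0$. Any two good points of an open ball $D\subset H_0$ are joined by a good path in $D$.
\end{lemma}

\begin{proof}
Let $\gamma_0$ be the segment between the two points. Take $a\le1/10$ smaller than $\dist(\gamma_0,\partial D)$ and than all the numbers $\delta_j$ of the endpoints. Let $b$ be given by Lemma \ref{l:detour} for $\theta'=\theta$. Choose $\Lambda=\lambda^n$ with $a/(\Lambda-1)\le b/2$.

Given $\gamma_{j-1}$, apply that lemma to $L^{nj}\gamma_{j-1}\subset H_{nj}$ and to the mirrors not parallel to $H_{nj}$, keeping the endpoints. Pull the result back to a path $\gamma_j$ in $H_0$. Then $|\gamma_j-\gamma_{j-1}|\le a\Lambda^{-j}$. The paths therefore converge to a path in $D$ on which $\delta_{nj}\ge\min(b/2,s_0)$ for all $j\ge1$. It is good by \eqref{e:delta}.

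For density, start from a constant path, leave the endpoints free, and let $a\to0$.
\end{proof}

\subsection{The displacement function}

Let $\nu=T\PP^k/TB$ be the normal bundle of $B^\circ$, and write $X^\perp\in\nu$ for the class of a vector $X$. The charts $\Xi_j$ give local frames $\partial_v$ of $\nu$, which are unique up to constant factors. A section of $\nu$, defined at least on the good points, is \emph{locally constant} if it is locally a constant multiple of $\partial_v$. By \eqref{e:model}, $Df$ preserves this property along terminal components, and multiplies $\partial_v$ by $\lambda^m$, where $m$ is the order of the component.

A vector $\dot f\in T_f\cH_d$ assigns to each $x$ a vector $\dot f(x)\in T_{f(x)}\PP^k$. For a good point $x$ define
\begin{equation}\label{e:phi}
\varphi_{\dot f}(x)=\sum_{j\ge0}\bigl(Df^j_{f(x)}\bigr)^{-1}\dot f(f^jx)^\perp\ \in\ \nu_{f(x)},
\end{equation}
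where the derivatives act on $\nu$. This is an analogue of the transversality sums of one-dimensional dynamics (see for instance \cite{Ts}). In the charts of Section \ref{s:mirrors}, with $m=m_1$, it reads
\begin{equation}\label{e:phichart}
\varphi_{\dot f}(y)=\sum_{j\ge0}\lambda^{-mj}V_j(\lambda^jy),\qquad\text{where}\quad \dot f(\Xi_j(y,0))^\perp=V_j(y)\,\partial_v .
\end{equation}
Each $V_j$ is holomorphic wherever $\lambda y$ is a regular point of $H_{j+1}$. By cocompactness of $\Gamma$, the series converges uniformly along every good path.

\begin{lemma}\label{l:ball}
If $\varphi_{\dot f}$ is constant on the good points of a ball $D\subset H_0$, then it is constant on all good points of $H_0$.
\end{lemma}

\begin{proof}
Write $\varphi_{\dot f}(y)=s_n(y)+\lambda^{-mn}\varphi_n(L^ny)$, where $s_n$ is the sum of the first $n$ terms and $\varphi_n$ is the displacement function of $H_n$. The function $s_n$ is holomorphic on the connected set $O=\{y\in H_0:L^ny\text{ is regular}\}$. So on the good points of $L^nD$, the function $\varphi_n$ agrees with a function holomorphic on the regular part of $L^nD$.

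Now $\varphi_n$ is invariant under the translations of $\Gamma$ that preserve $H_n$. For large $n$, the corresponding translates of $L^nD$ cover $H_n$. Since good points are dense, $\varphi_n$ extends holomorphically to the whole regular part of $H_n$. Thus $\varphi_{\dot f}$ extends holomorphically to $O$, and the identity principle applies.
\end{proof}

\subsection{The displacement is generically nonconstant}

\begin{proposition}\label{p:W}
There is an entry $H_0$ such that
$$W=\{\dot f\in T_f\cH_d:\ \varphi_{\dot f}\text{ is constant on the good points of }H_0\}$$
is a proper linear subspace.
\end{proposition}

\begin{proof}
The set $W$ is always a linear subspace. Suppose that $\varphi_{\dot f}$ is constant on every entry, for every $\dot f$.

We use two kinds of deformation. First, add $tP\cdot p$ to a homogeneous lift of $f$, where $P$ is a form of degree $d$ and $p\in\CC^{k+1}\setminus\{0\}$. Then $\dot f(x)=0$ where $P(x)=0$, and elsewhere $\dot f(x)$ points along the line from $f(x)$ to the point $p\in\PP^k$.

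Second, take $\dot f=X\circ f$ for a holomorphic vector field $X$ on $\PP^k$. Then $\varphi_{\dot f}=\Psi_X\circ f$, where $\Psi_X$ is defined on the good points of the terminal components and satisfies
\begin{equation}\label{e:psi}
\Psi_X(fx)=Df\,\bigl(\Psi_X(x)-X(x)^\perp\bigr).
\end{equation}
By assumption, $\Psi_X$ is locally constant on the image of every entry. For a linear form $h$, let $X_{h,p}$ be the vector field induced by the linear map $z\mapsto h(z)p$. At a point $x\in B^\circ$ of a component $Z$, we have $X_{h,p}(x)^\perp=0$ exactly when $h(x)=0$ or $p$ lies in the projective tangent hyperplane $T_xZ$.

Fix an entry component $C$ and put $Z_j=f^j(C)$. We shall use the formula
$$\deg(f|_Z)\,\deg f(Z)=d^{k-1}\deg Z$$
for irreducible hypersurfaces $Z$.

\emph{Step 1: $Z_2$ is not the image of an entry, and $d\deg Z_2\le2(k+1)$.} If it were, \eqref{e:psi} would make $X^\perp$ locally constant on $Z_1$ for every $X$. This fails for $X_{h,p}$ when $\{h=0\}$ cuts $Z_1$ transversally at $x$ and $p\notin T_xZ_1$. So, by \eqref{e:model}, the divisor $f^*Z_2$ is reduced and contained in $B$. Now use \eqref{e:deg}.

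\emph{Step 2: if $\deg(f|_C)>1$, then $d=2$ and $C$ is a line.} Take two inverse branches $c,c'$ of $f|_C$, with disjoint images, over a small ball of $Z_1\cap B^\circ$. The holomorphic section
$$\dot f(c(x))^\perp-\dot f(c'(x))^\perp$$
equals $\varphi_{\dot f}(c(x))-\varphi_{\dot f}(c'(x))$ at good points, so it is constant.

Take $x_1\ne x_2$ in the ball. If $d\ge3$, a product $P$ of $d$ linear forms can vanish at $c(x_1),c'(x_1),c'(x_2)$ and not at $c(x_2)$. If $C$ is not a line, we can choose $x_1$ so that $c(x_2),c'(x_2),c'(x_1)$ are not collinear, and then this is possible for $d=2$ as well. With $p\notin T_{x_2}Z_1$, the section vanishes at $x_1$ and not at $x_2$, a contradiction.

\emph{Step 3: if a terminal component $Z$ is not a hyperplane and $\deg(f|_Z)>1$, then $\Psi_X$ is not locally constant on $Z$ for some $X=X_{h,p}$. For $k=2$, the point $p$ can be taken on any given line.} Over a small ball, take two inverse branches of $f|_Z$ with disjoint images, and denote corresponding points by $x$ and $x'$. If $\Psi_X$ is locally constant on $Z$, then by \eqref{e:psi} so is
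$$Df\,X(x)^\perp-Df\,X(x')^\perp.$$
Choose $x_1,x_2$ such that $T_{x_1}Z\ne T_{x_2}Z$ and $x_2,x_2',x_1'$ are not collinear. Let $h$ vanish at $x_1',x_2'$ and not at $x_2$, and let $p\in T_{x_1}Z\setminus T_{x_2}Z$. The displayed section then vanishes for $x_1$ and not for $x_2$. When $k=2$, the tangent lines of $Z$ are not concurrent. So for generic $x_1,x_2$ we can take for $p$ the intersection of $T_{x_1}Z$ with the given line.

\emph{Step 4: reduction to $k=d=2$.} Suppose $\deg(f|_C)=1$. Then $\deg Z_1\ge d^{k-1}\ge2$, and Step 3 gives $\deg(f|_{Z_1})=1$. Hence $d\deg Z_2\ge d^{2k-1}>2(k+1)$, against Step 1. So Step 2 applies. Thus $k=d=2$, and both $C$ and $Z_1$ are lines.

\emph{Step 5: the remaining case.} Now $\deg B\le6$, and $Z_2\ne Z_1$ by Step 1. If some $Z_j$ is a conic, then $\deg(f|_{Z_j})>1$. Otherwise $B$ would contain a line, a conic and a quartic.

For $p\in Z_1$ the field $X=X_{h,p}$ is tangent to $Z_1$, so \eqref{e:psi} makes $\Psi_X$ locally constant on $Z_2$. By Step 3, $Z_2$ is not a conic. So it is a line, and $\deg(f|_{Z_1})=2$.

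Call a section $\sigma$ of $\nu$ over $Z$ \emph{symmetric} if $Df\,\sigma(x)=Df\,\sigma(x')$ for all good $x,x'\in Z$ with the same image. By \eqref{e:psi}, $\Psi_X-X^\perp$ is always symmetric. On the other hand:
\begin{itemize}
\item[$(*)$] If $\deg(f|_Z)>1$ and $p\notin T_xZ$ for generic $x$, then $X_{h,p}^\perp$ is not symmetric on $Z$ for some $h$.
\end{itemize}
Indeed, it suffices to take $h(x')=0\ne h(x)$.

Since $\varphi$ is constant on a lift of $C$, the sections $\Psi_X|_{Z_1}$ span a space of dimension at most one. Suppose one of them is nonzero with $X$ tangent to $Z_1$. It is then symmetric, so all of them are. Hence $X^\perp$ is symmetric on $Z_1$ for every $X$, against $(*)$.

Thus, for $X$ tangent to $Z_1$, the section $\Psi_X$ vanishes on $Z_1$ and therefore on $Z_2$. So $X^\perp$ is symmetric on $Z_2$. Applying $(*)$ with $p\in Z_1\setminus Z_2$, we get $\deg(f|_{Z_2})=1$. Hence $Z_3$ is a conic, and $\deg(f|_{Z_3})>1$.

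Finally, let $p$ be the point $Z_1\cap Z_2$. Each $X=X_{h,p}$ is tangent to both lines, so $\Psi_X$ vanishes on $Z_3$. Then $X^\perp$ is symmetric on $Z_3$ for all $h$. This contradicts $(*)$.
\end{proof}

\section{Parametric version of Theorem \ref{t:A}}\label{s:param}

Fix $H_0$ and $W$ as in Proposition \ref{p:W}.

\begin{theorem}\label{t:param}
Let $(f_\tau)$ be a holomorphic family over a neighborhood of $0$ in $\CC^l$, with $f_0=f$. Let $\tau_i\to0$ be nonzero parameters with $\tau_i/|\tau_i|\to\xi$. Suppose that the derivative $\dot f$ of the family at $0$ in the direction $\xi$ does not belong to $W$. Then $\tau_i$ is in the bifurcation locus of the family for all large $i$.
\end{theorem}

Put $g_i=f_{\tau_i}$ and $t_i=|\tau_i|$, so that $g_i=f+t_i\dot f+o(t_i)$ in a chart of $\cH_d$. It suffices to find, inside any subsequence, a further subsequence of bifurcation parameters. We therefore pass to subsequences freely. Write $m=m_1$ and $e=m_1/m_0\ge2$.

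\subsection{A critical sheet}

When $e\ge3$ the critical component $\pi(H_0)$ may split under perturbation, so we first select one sheet.

Project $\PP^k$ to $\PP^{k-1}$ from a point outside $\Crit f$. The reduced hypersurface $\Crit g_i$ is a branched cover of $\PP^{k-1}$, and its discriminant is a nonzero polynomial of bounded degree. After normalization, these polynomials converge along a subsequence to a nonzero polynomial. Over a small ball away from its zeros, $\Crit g_i$ is a union of boundedly many uniformly bounded graphs. By Montel's theorem we may assume that these converge. Their limits cover the part of $\Crit f$ over the ball, so one of the limits lies in $\pi(H_0)$.

Read this sheet in the chart $\Xi_0$ near a generic point. We obtain a ball $D\subset H_0$ and holomorphic functions $\zeta_i\to0$ on $D$ such that $\Xi_0(y,\zeta_i(y))$ is critical for $g_i$. By \eqref{e:model}, the Jacobian of $g_i$ in the charts $\Xi_0,\Xi_1$ is a nonzero multiple of $v^{e-1}$ plus $O(t_i)$. Hence
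\begin{equation}\label{e:zeta}
\zeta_i^{\,e}=O\bigl(t_i^{e/(e-1)}\bigr)=o(t_i).
\end{equation}

By Lemma \ref{l:ball}, $\varphi=\varphi_{\dot f}$ is not constant on the good points of $D$. By Lemma \ref{l:good}, there is a good path $\gamma$ in $D$ along which $\varphi$ is continuous and not constant. Passing to a subpath, we may also assume that $\varphi\circ\gamma$ takes its values in an open disk that does not contain $0$.

\subsection{Iterating the sheet}

Choose $r>0$ such that the $2r$-neighborhood of $\gamma$ lies in $D$, and $\delta_j>10\lambda r$ along $\gamma$ for all $j\ge1$. In the $j$-th chart consider
$$U_j=\{(y,v):\ \dist(y,\lambda^j\gamma)<2r,\ |v|<r^{m_j}\}.$$
Near $F_j(U_j)$ the map $\Xi_{j+1}$ has local inverses. By cocompactness of $\Gamma$, their bounds are independent of $j$. So for large $i$ there are holomorphic maps $G_{i,j}$ on $U_j$ with $\Xi_{j+1}\circ G_{i,j}=g_i\circ\Xi_j$ and
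\begin{equation}\label{e:G}
G_{i,j}=F_j+t_i\Theta_j+o(t_i),
\end{equation}
uniformly in $j$. The maps $\Theta_j$ are holomorphic and uniformly bounded. Their last components satisfy $\Theta^v_j(y,0)=V_j(y)$.

Fix $s\in[0,1]$, and let $D_j$ be the ball of radius $r$ about $\lambda^j\gamma(s)$ in $\CC^{k-1}$. Start with $\psi_0=\zeta_i$ on $D_0$. Suppose that $\psi_j$ is holomorphic on $D_j$ with $|\psi_j|<r^{m_j}$. On its graph, the first component of $G_{i,j}$ is the holomorphic map $y\mapsto\lambda y+O(t_i)$. For large $i$, this map has a holomorphic inverse branch $D_{j+1}\to D_j$, which is $O(t_i)$-close to $y\mapsto y/\lambda$. So the image of the graph contains the graph of a function $\psi_{j+1}$ on $D_{j+1}$.

By \eqref{e:zeta} and \eqref{e:G}, $\psi_1=O(t_i)$, and $\sup|\psi_{j+1}|\le\lambda^m\sup|\psi_j|+O(t_i)$ for $j\ge1$. Hence
$$\sup|\psi_j|\le C\,t_i\lambda^{m(j-1)},$$
with $C$ independent of $i$, $j$ and $s$. The construction thus continues up to $N=N_i$, the largest integer with $Ct_i\lambda^{m(N-1)}<r^m$. We have $N_i\to\infty$, and we may assume that $t_i\lambda^{m(N_i-1)}\to\beta>0$.

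Take $y_N\in D_N$, and let $(y_j,v_j)$ be the successive preimages of $(y_N,\psi_N(y_N))$ on these graphs. Then
$$|y_j-\lambda^j\gamma(s)|\le r\lambda^{j-N}+O(t_i).$$
So for fixed $j$ we have $(y_j,v_j)\to(\lambda^j\gamma(s),0)$ as $i\to\infty$. Summing the last components of \eqref{e:G} and using \eqref{e:zeta}, we get
$$\frac{\psi_N(y_N)}{t_i\lambda^{m(N-1)}}=\sum_{j=0}^{N-1}\lambda^{-mj}\,\Theta_j^v(y_j,v_j)+o(1).$$
The terms are dominated by a geometric series. Comparing with \eqref{e:phichart} gives
\begin{equation}\label{e:limit}
\sup_{D_N}\,\bigl|\psi_N-\beta\varphi(\gamma(s))\bigr|\longrightarrow0\qquad\text{uniformly in }s.
\end{equation}

\subsection{Connection to the blender}

\begin{proof}[Proof of Theorem \ref{t:param}]
Let $S_i\subset D$ be the union, over $s$, of the preimages of the balls $D_N$ under the inverse branches above. By \eqref{e:limit} and the choice of $\gamma$, one branch of the $m$-th root is defined on all the values of $\psi_N$. We immerse $S_i$ in $\CC^k$ by
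$$y_0\longmapsto(y,u)=\bigl(y_N,\ \psi_N(y_N)^{1/m}\bigr),$$
using the coordinates attached to $H_N$. Then $\pi(S_i)\subset g_i^N(\Crit g_i)$. Let $\gamma_i(s)\in S_i$ be the point for which $y_N=\lambda^N\gamma(s)$. It depends continuously on $s$.

We check Definition \ref{d:route} for $(S_i,\gamma_i)$. By \eqref{e:limit}, the height $u$ along $\gamma_i$ converges uniformly to $(\beta\varphi\circ\gamma)^{1/m}$. This function does not vanish, so $\gamma_i$ stays at a definite distance from $H_N$. Since $|u|<r$, it stays at distance at least $r$ from the other mirrors. This gives \textbf{R}-1.

Near $\gamma_i(s)$, the hypersurface is a graph over a ball of radius $r$, and the function defining it converges uniformly to a constant. Cauchy's estimates give \textbf{R}-2 with radius $r/2$. They also show that the tangent planes approach the direction of $H_N$. Finally, the limiting height is not constant along the path, which gives \textbf{R}-3.

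Hence there are $\eta,w>0$ such that $(S_i,\gamma_i)$ is an $(\eta,r/2,w)$-route for all large $i$. Proposition \ref{p:blender} provides $n$ and $Y$, independent of $i$, such that for large $i$ some point of $g_i^{N_i}(\Crit g_i)$ has its forward $g_i^n$-orbit in $Y$. By Proposition \ref{p:criterion}, $\tau_i$ is in the bifurcation locus for large $i$.
\end{proof}

\section{Proof of main theorems}\label{s:proofs}

\subsection{Theorems \ref{t:A} and \ref{t:B}: Latt\`es maps}

\begin{proof}[Proof of Theorem \ref{t:A}]
Use a chart of $\cH_d$ centered at $f$. For every $\varepsilon>0$ there is $\delta>0$ such that the open set
$$\{\tau:\ |\tau|<\delta,\ \dist(\tau,W)>\varepsilon|\tau|\}$$
is contained in $\Bif$. Otherwise some parameters outside $\Bif$ would tend to $0$ with a limiting direction outside $W$, against Theorem \ref{t:param}. Since $W$ is a proper subspace, the proportion of a ball about $0$ occupied by this cone tends to $1$ as $\varepsilon\to0$.
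\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
No nonzero complex multiple of $\partial_\tau f_\tau|_{\tau=0}$ lies in $W$. By Theorem \ref{t:param} and compactness of the circle of directions, the bifurcation locus contains a punctured neighborhood of $0$. It is closed, so it also contains $0$.
\end{proof}

\subsection{Theorem \ref{t:C}: separation instead of covering}

We build a system in which the pieces are separated, so that the orbit of the critical hypersurface never has a choice of itinerary.

\begin{proof}[Proof of Theorem \ref{t:C}]
\emph{Step 1: the model.} Use coordinates $(z,w)\in\CC\times\CC^{k-1}$. Let $\Sigma\subset\CC^{k-1}$ be the set of points whose coordinates are $d$-th roots of unity, and let $\omega_0=(1,\dots,1)$. Choose an affine function $a(w)$ with $a(\omega_0)=0$ whose values at distinct points of $\Sigma$ are at least $10$ apart. Put $\rho=4+\max_\Sigma|a|$ and $P(z)=z^d+z^2$. The zeros and critical points of $P$ lie in the closed unit disk. Its critical points are simple, and $0$ is the only one at which $P$ vanishes. For $|s|\le\rho$ define
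$$\Phi_s(z,w)=\bigl(KP(z-a(w))+\rho\,a(w)+s,\ R(w_1^d-1),\dots,R(w_{k-1}^d-1)\bigr).$$
The terms of degree $d$ vanish together only at the origin, so $\Phi_s\in\cH_d$.

Let $\Delta$ be the open polydisk of radius $2$ in $\CC^{k-1}$, and let $\mathbb B=\{|z|\le\rho\}\times\overline\Delta$. Around each $\omega\in\Sigma$ take a small closed polydisk $\Delta_\omega\subset\Delta$ on which $w\mapsto(w_j^d)_j$ is injective and $|a-a(\omega)|<1/2$. Set
$$U_\omega=\{|z-a(\omega)|<2\}\times\operatorname{int}\Delta_\omega.$$
An \emph{$\omega$-graph} is a holomorphic graph $z=\psi(w)$ over $\Delta_\omega$ with $|\psi-a(\omega)|<3$.

Take $K$ large, then $R$ large, and then a small neighborhood $\cV$ of $\{\Phi_s:|s|\le\rho\}$ in $\cH_d$. Every $g\in\cV$ has the following properties.
\begin{enumerate}
\item $g^{-1}(\mathbb B)\subset\bigcup_\omega U_\omega$.
\item The critical points in $g^{-1}(\mathbb B)$ lie on a single $\omega_0$-graph, which consists of critical points and depends holomorphically on $g$.
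\item The part of an $\omega$-graph that $g$ sends into $\CC\times\Delta$ is mapped biholomorphically onto a graph over $\Delta$ of oscillation less than $1$.
\end{enumerate}
For (1), if $\Phi_s(z,w)\in\mathbb B$, then $w$ is $O(1/R)$-close to $\Sigma$ and $z-a(w)$ is close to a zero of $P$. The inclusion persists by compactness.

For (2), the critical set of $\Phi_s$ over $\Delta_\omega$ consists of the simple sheets $z=a(w)+\zeta$ with $P'(\zeta)=0$. These persist holomorphically. On them, the first coordinate of $\Phi_s$ is $KP(\zeta)+\rho a(w)+s$. Its modulus exceeds $2\rho$ unless $\zeta=0$ and $\omega=\omega_0$.

For (3), Rouch\'e's theorem shows that the $w$-component of $g$ on the graph takes each value in $\Delta$ exactly once, at a point $O(1/R)$-close to $\omega$. By Cauchy's estimates, the $z$-component varies there by $O(K/R)$.

The image graph in (3) meets at most one $U_{\omega'}$. If it does meet one, it restricts to an $\omega'$-graph. The inverse maps $\Delta\to\Delta_\omega$ given by (3) are uniform contractions for the Kobayashi metric of $\Delta$. Finally, (1) and the equidistribution of preimages give $J_g\subset\bigcup_\omega U_\omega$.

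\emph{Step 2: $\Bif\cap\cV$ is nowhere dense.} Call a point \emph{trapped} if its forward orbit stays in $\mathbb B$. By (2) and (3), two trapped critical points have iterates on a common graph at all times. By contraction they coincide. So $g$ has at most one trapped critical point $c(g)$. The set $\cN\subset\cV$ of maps that have one is closed, and $c$ is continuous on it, by compactness and uniqueness.

Every Misiurewicz parameter in $\cV$ belongs to $\cN$, because $J_g$ is totally invariant. We claim that none lies in the interior of $\cN$. On a ball contained in $\cN$, the itinerary of $c(g)$ through the sets $U_\omega$ is constant, by continuity. The corresponding graphs and contractions depend holomorphically on $g$, and hence so does $c(g)$.

Suppose that $g_0^N(c(g_0))=p(g_0)$, where $g_0$ is in this ball and $p(g)$ is a repelling point of period $n$. The holomorphic maps
$$g\longmapsto g^{N+jn}(c(g))-p(g),\qquad j\ge0,$$
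are uniformly bounded near $g_0$ and vanish at $g_0$. If the first is not identically zero, restrict it to a disk through $g_0$ on which it is not. Its lowest nonzero Taylor coefficient is multiplied by $Dg_0^n(p(g_0))$ each time $j$ increases. It is therefore unbounded, against Cauchy's estimates. So the relation persists, and $g_0$ is not Misiurewicz.

By Theorem \ref{t:BBD}, $\Bif\cap\cV$ is contained in the boundary of the closed set $\cN$, which is nowhere dense.

\emph{Step 3: $\Bif\cap\cV$ is nonempty.} Fix $\omega_1\ne\omega_0$. By (1) and (2), $g$ restricts to an unramified covering of $\operatorname{int}\mathbb B$ by a nonempty subset of $U_{\omega_1}$. So it has an inverse branch $\operatorname{int}\mathbb B\to U_{\omega_1}$. The fixed point of this branch is repelling for $g$. It lies in $J_g$, being a limit of preimages of points of $J_g$.

For $g=\Phi_s$, write this point as $(z(s),\omega_1)$. The function $z(s)$ is holomorphic and $|z(s)|<\rho-2$. Over $\omega_1$, the image of the critical graph has first coordinate $s+\epsilon$, where $\epsilon=O(1/R)$ does not depend on $s$. By Rouch\'e's theorem, $s+\epsilon-z(s)$ has exactly one zero in $|s|<\rho$. This gives a Misiurewicz parameter in $\cV$, which belongs to $\Bif$ by Theorem \ref{t:BBD}.
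\end{proof}

\section{Some remarks and open problems}\label{s:problems}

\subsection{The exceptional directions}

By Theorem \ref{t:param}, stable maps can approach a Latt\`es map only tangentially to $W$. In those directions the displacement is constant to first order, and our argument gives no information.

\begin{problem}\label{q:interior}
Does every Latt\`es map of $\PP^k$, $k\ge2$, lie in the interior of $\Bif$?
\end{problem}

Propositions \ref{p:criterion} and \ref{p:blender} hold in a full neighborhood of $f$, so the difficulty lies in producing a route. Remark \ref{r:sym} shows that routes with uniform constants cannot exist for every nearby map.

\subsection{Covering versus separation}

Theorems \ref{t:A} and \ref{t:C} describe opposite situations. In the first, a postcritical hypersurface has many possible continuations. In the second, it has at most one.

\begin{problem}
Let $g\in\Bif$ satisfy $J_g=\PP^k$. Is $g$ in the closure of the interior of $\Bif$? Is it enough that $\mu_g$ has dimension greater than $2$?
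\end{problem}

\end{document}
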